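\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\A}{\mathbf A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Gal}{Gal}
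\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Hilbert irreducibility for algebraic groups]{Hilbert irreducibility for all connected algebraic groups: Orders of Reductions, Vector Extensions and Recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a connected algebraic group $G$ over a finitely generated field, and a finitely generated Zariski dense subgroup $\Gamma$ of its rational points, we prove Hilbert's irreducibility theorem for $\Gamma$. A cover of $G$ which remains connected after pullback by isogenies has integral fibers over an entire coset of finite index in $\Gamma$. In particular, $\Gamma$ has the weak Hilbert property. This extends theorems of Corvaja and Zannier for linear groups, and of Corvaja, Demeio, Javanpeykar, Lombardo and Zannier for abelian varieties, to arbitrary extensions of an abelian variety by a linear group. The proof works in every characteristic, and it also yields Pisot's $d$-th root conjecture in characteristic $p>0$.
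\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a smooth connected algebraic group over a finitely generated field $K$, and let $\Gamma\subseteq G(K)$ be a finitely generated Zariski dense subgroup. A \emph{cover} of $G$ will mean a finite \'etale morphism $X\to U$, where $U\subseteq G$ is dense and open and $X$ is geometrically connected. When $G=\Ga$ and $\Gamma=\Z$, Hilbert's irreducibility theorem says that every cover has integral fibers over many points of $\Gamma$. For other groups there is an obstruction, since the whole of $\Gamma$ lifts along any isogeny $G'\to G$ after a finite extension of $K$. Following Zannier \cite{Zan10}, we say that a cover \emph{satisfies \textup{(PB)}} if $X\times_GG'$ is connected for every \'etale isogeny $G'\to G_{\overline K}$ with $G'$ connected.

The purpose of this article is to show that isogenies are the only obstruction, with no hypothesis on $G$.

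\begin{thmA}[Hilbert irreducibility]
Let $X_i\to U_i$ be finitely many covers of $G$ satisfying \textup{(PB)}. Then there is a coset $C$ of a subgroup of finite index in $\Gamma$ such that, for all $i$ and all $\gamma\in C$, we have $\gamma\in U_i(K)$ and the fiber of $X_i$ over $\gamma$ is integral.
\end{thmA}

\begin{thmB}[Rational points on covers]
Let $X_i\to U_i$ be finitely many covers of $G$, none of which is the restriction of an isogeny over $\overline K$. Then there is a coset of a subgroup of finite index in $\Gamma$ which lies in every $U_i(K)$ and meets the image of no $X_i(K)$.
\end{thmB}

Such a coset is Zariski dense, and a ramified cover is never an isogeny. Thus Theorem B says in particular that $(G,\Gamma)$ has the \emph{weak Hilbert property}. It applies, for instance, to the integral points of a semiabelian variety whenever these are dense.

Results of this kind begin with Zannier's proof of Pisot's $d$-th root conjecture \cite{Zan00}. In characteristic zero, tori were treated by Ferretti and Zannier \cite{FZ,Zan10}, linear groups by Corvaja \cite{Cor}, and certain powers of elliptic curves by Zannier \cite{Zan10}, who put the problem in the setting of general algebraic groups. The case of abelian varieties is the main theorem of Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ}. We refer to \cite{Jav} for abelian varieties over arbitrary function fields of characteristic zero, and to the survey \cite[Section 4]{FJ} for further developments. To our knowledge, the problem has remained open for non-split extensions of an abelian variety by $\Gm$ or by $\Ga$. These are the groups that require new arguments here.

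To see why, recall the method of \cite{Zan10,CDJLZ}, which we also follow in outline. One first finds a torsion point $\zeta$ whose fiber has no rational point. One then uses Kummer theory and Chebotarev's theorem to find a prime modulo which $\zeta$ is congruent to an element of $\Gamma$. Each step breaks down for one type of extension.

For extensions by a torus it is the second step that fails. Jacquinot and Ribet \cite{JR} found points of infinite order whose division points are essentially defined over the torsion field, so that Kummer theory has nothing to offer. We replace it with the following statement. Here $v$ runs over the closed points of a model of $K$, and $\alpha(v)$ denotes reduction at $v$.

\begin{thmC}[Orders of reductions, Proposition \ref{prop.toric}]
Let $G$ be a semiabelian variety with toric part $T\neq0$, let $\alpha\in G(K)$ generate a dense subgroup, and let $\ell$ be a prime invertible in $K$. Then for each $i$ there is a $v$ such that some multiple of $\alpha(v)$ is a point of $T$ of order $\ell^i$.
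\end{thmC}

For extensions by a vector group the first step fails. In \cite{CDJLZ} the point $\zeta$ is lifted from a finite field, where it is found by the Lang--Weil estimate. For a vector extension $E$, the points of order prime to $p$ in characteristic $p$ all lie on the proper subvariety $pE$, whose degree grows with $p$. We therefore need a Bertini theorem for these particular subvarieties.

\begin{thmD}[Reductions of vector extensions, Corollary \ref{cor.vector}]
Let $E$ be an extension of an abelian variety by a vector group in characteristic zero, with only constant regular functions. Let $Z$ be a Galois cover of $E$ satisfying \textup{(PB)}. Then for all closed points $w$ in a dense open subset of a model of $K$, the restriction of $Z$ to the abelian variety $pE_w$ is geometrically connected and satisfies \textup{(PB)}. Here $p$ is the residue characteristic of $w$.
\end{thmD}

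Several ideas in the proofs are borrowed. The description of the reduction of a point by means of the Galois action on its division points is as in Pink's work \cite{Pink}. The quadratic term behind Theorem C is the one that appears, as a Weil pairing, in Bertrand and Edixhoven's formula for the order of a Ribet section \cite{BE}. The proof of Theorem D uses Siu's inequality in the manner of Yuan's equidistribution theorem \cite{Yuan}. It also plays ramification against tangency, as in the work of Yamanoi \cite{Yam} and Gao \cite{Gao}.

\section{Sketch of the main ideas in three cases}

This section is only an overview, and nothing in it is used later. We take $\Gamma=\Z\alpha$ and write commutative groups additively.

Suppose first that $G$ is a torus. The systems of $\ell$-power division points of $\alpha$, taken up to torsion, form an affine space $\A$ under the rational Tate module. A Frobenius element $\sigma$ at $v$ has exactly one fixed point $b(\sigma)\in\A$. The position of $b(\sigma)$ modulo the integral Tate module is the $\ell$-primary component of $\alpha(v)$. Kummer theory says that the Galois group contains many translations of $\A$. Conjugating by these moves $b(\sigma)$ wherever we like, so any given torsion point is a multiple of $\alpha$ modulo some prime.

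Now let $G$ be an extension of an elliptic curve by $\Gm$, so that $\A$ has dimension three. For the points of \cite{JR}, the Galois group contains no translations of $\A$. It does contain unipotent transformations, however, and their orbits are parabolas
\[
s\longmapsto sa+\tfrac12s^2\lambda(a),
\]
with the quadratic term pointing along $\Gm$. As $s$ acquires a large denominator, the quadratic term dominates. Consequently the order of $\alpha(v)$ can be much larger than the order of its image in the elliptic curve, and the multiples of $\alpha(v)$ include roots of unity of large order. This suffices. Either the cover essentially comes from the elliptic curve, and we use induction, or it stays connected on a general coset of $\Gm$, and we need only move inside that coset.

Finally, let $E$ be the non-split extension of an elliptic curve by $\Ga$, and take a double cover branched along a curve $B$ with finite stabilizer. Modulo $p$, the curve $pE$ is an elliptic curve tangent to an invariant vector field. Its intersection number with $B$ is proportional to $p$. If the cover split over $pE$, every point of intersection would be a tangency. But an invariant vector field has only boundedly many tangencies with $B$. For a general cover the sheet over $pE$ might try to avoid the ramification divisor, and Siu's inequality is what prevents this.

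\section{Covers and translations}

\begin{convention}
Algebraic groups are smooth and connected. Two covers are identified if they agree over a dense open set. A cover \emph{is an isogeny} if over $\overline K$ it is the restriction of an \'etale isogeny. Since the kernel of an \'etale isogeny is central, intermediate covers and translates of an isogeny are again isogenies. Over an algebraically closed field, $\overline X$ denotes the normalization of $G$ in $X$. We set
\[
d=(\deg X)!,
\]
so that every monodromy group of $X$ has order dividing $d$.

A \emph{model} of $K$ is a regular integral affine scheme $S$ of finite type over $\Z$ with function field $K$. We shrink it so that $G$, $\Gamma$ and $X\to U$ extend over $S$, and write $\cU$ for the extension of $U$. By Chebotarev's theorem \cite[Chapter 9]{Ser}, Frobenius elements at closed points are dense in $\pi_1(S')$ for every dense open $S'\subseteq S$. We may assume $K$ infinite, as otherwise $G$ is trivial.
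\end{convention}

\begin{definition}
A cover is \emph{minimal} if it has degree at least $2$, its geometric monodromy group is primitive, and it is not an isogeny. A cover $X\to U$ is \emph{obstructed} if there are $\gamma\in\Gamma\cap U(K)$ and $\sigma\in\Gal_K$ such that $\sigma$ has no fixed point on the geometric fiber over $\gamma$.
\end{definition}

A normal subgroup of a primitive group is trivial or transitive, so minimal covers satisfy (PB). A cover which is obstructed over a finite extension of $K$ is obstructed over $K$. By Jordan's lemma, a transitive group of degree at least $2$ has an element without fixed points. Hence a cover of degree at least $2$ with one integral fiber over $\Gamma$ is obstructed.

\begin{proposition}\label{prop.reduce}
Suppose that all minimal covers of groups of dimension at most $n$ are obstructed, for all $K$ and $\Gamma$. Then Theorems A and B hold in dimension at most $n$.
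\end{proposition}

\begin{proof}
Both conclusions may be checked after a finite extension of $K$. Let $X$ be minimal. By Chebotarev's theorem there are $\gamma\in\Gamma$ and a closed point $v$ with $\gamma(v)\in\cU$, such that the fiber over $\gamma(v)$ has no rational point. The elements of $\Gamma$ congruent to $\gamma$ modulo $v$ form a coset of finite index, and this coset avoids the image of $X(K)$. Subgroups of finite index in $\Gamma$ are again finitely generated and dense, and translates of minimal covers are minimal. We may therefore repeat the argument inside this coset, and so avoid any finite set of minimal covers.

Now suppose that $Y$ is not an isogeny. After extending $K$ we can factor it as $Y\to X\to G'\to G$, where $G'$ is its largest intermediate isogeny and $X$ is a minimal cover of $G'$. We can also assume that the preimage $\Gamma'$ of $\Gamma$ consists of $K$-points. Choose a coset of finite index in $\Gamma'$ avoiding all translates of $X$ by the kernel of $G'\to G$. Its image in $\Gamma$ avoids $Y(K)$. Repeating this for each cover proves Theorem B.

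For Theorem A, extend $K$ so that the Galois closure $Z_i$ of $X_i$ is geometrically connected, with group $H_i$. If $D\subseteq H_i$ is intransitive on the fiber of $X_i$, then $X_i\times_G(Z_i/D)$ is disconnected. Thus $Z_i/D$ is not an isogeny, by (PB). Apply Theorem B to all of these covers. Over the resulting coset, the Galois group of the fiber of $X_i$ lies in no intransitive subgroup.
\end{proof}

For the rest of this section the ground field $k$ is algebraically closed. We call a commutative group \emph{divisible} if every multiplication $[m]$ is surjective, hence an isogeny. In characteristic zero this is automatic, and in characteristic $p$ it means semiabelian.

\begin{lemma}\label{lem.stable}
Let $X$ be a cover of a divisible group, and let $e$ be a multiple of the order of its monodromy group. Then the monodromy group of $[em]^*X$ does not depend on $m\geq1$. In particular, $X$ satisfies \textup{(PB)} if and only if $[e]^*X$ is connected, and in that case $[m]^*X$ is connected for all $m$.
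\end{lemma}

\begin{proof}
Each $[m]$ is a purely inseparable isogeny followed by an \'etale one, and an \'etale isogeny of degree $m$ is dominated by $[m]$. So the group in question is the subgroup corresponding to the largest isogeny below the Galois closure of $X$.
\end{proof}

\begin{lemma}\label{lem.homogeneous}
Let $Z$ be a Galois cover of $G$ with group $H$, and let $\varphi\colon V\to G$ be a dominant morphism from a normal variety. If $(g,v)\mapsto g\varphi(v)$ lifts to an $H$-equivariant rational map $a\colon Z\times V\dashrightarrow Z$, then $Z$ is an isogeny.
\end{lemma}

\begin{proof}
By normality and finiteness, $a$ extends to $\overline Z\times V\to\overline Z$. Each $a(-,v)$ is an automorphism lying over a right translation. The branch locus is thus stable under a dense set of translations, so it is empty.

Choose $e\in\overline Z$ over the identity, and pull the torsor $\overline Z\to G$ back along the product map $\overline Z\times\overline Z\to G$. The map $v\mapsto a(e,v)$ is dominant, so $a$ splits this torsor on the geometric generic fiber of the second projection. The torsor is also trivial on $\{e\}\times\overline Z$. It is therefore trivial on the generic fiber, and hence everywhere by normality. So multiplication lifts to $\overline Z\times\overline Z\to\overline Z$ with $(e,e)\mapsto e$. The group axioms follow from the uniqueness of lifts.
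\end{proof}

The next lemma drives our induction.

\begin{lemma}\label{lem.dichotomy}
Let $X$ be a minimal cover of $G$, with Galois closure $Z$ and group $H$. Let $N\subseteq G$ be a divisible commutative subgroup. Then one of the following holds.
\begin{itemize}
\item[(a)] For each dominant morphism $\varphi\colon V\to N$ from a normal variety, the pullback of $X$ along $v\mapsto g\varphi(v)$ is nonempty and connected for general $g\in G$.
\item[(b)] There is an action of $N$ on $\overline Z$ which commutes with $H$ and lies over $(g,n)\mapsto gn^d$.
\end{itemize}
If \textup{(b)} holds and $G$ is commutative and divisible, then $[d]^*X$ is the pullback of a cover of $G/N$ satisfying \textup{(PB)}.
\end{lemma}

\begin{proof}
Given $\varphi$, we may translate so that $\varphi(v_0)=1$ for some $v_0\in V$. Let $\eta$ be the generic point of $G$, and pull $Z$ back along $v\mapsto\eta\varphi(v)$. This gives an $H$-torsor over an open subset of $V_{k(G)}$ containing $v_0$. Its fiber at $v_0$ is the generic fiber of $Z$, so its arithmetic monodromy group is $H$. Its geometric monodromy group $H_\varphi$ is therefore normal in $H$, and so is transitive or trivial. If $H_\varphi$ is always transitive, then (a) holds.

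Suppose that $H_\varphi$ is trivial. The torsor is then constant, so it is identified with its fiber at $v_0$. This gives an equivariant morphism $a\colon\overline Z\times V\to\overline Z$ over $(g,v)\mapsto g\varphi(v)$, with $a(-,v_0)$ the identity. For $g\in U(k)$, the map $a$ preserves each component of the restriction of $Z$ to $gN$. By Lemma \ref{lem.homogeneous}, these components are isogenies of $N$. Their degree divides $d$, so $Z$ splits along $n\mapsto gn^d$. Hence $H_{[d]}$ is not transitive, and must be trivial. Repeating the construction with $\varphi=[d]$ and $v_0=1$ gives $\overline Z\times N\to\overline Z$. By the uniqueness of lifts this is an action, which proves (b).

For the last assertion, $N$ acts on $\overline X\times_{G,[d]}G$ by $n\cdot(x,g)=(a(x,n),g+n)$. This scheme therefore descends along the torsor $G\to G/N$, and gives a cover $X'$. The pullback of $[m]^*X'$ to $G$ is $[dm]^*X$, which is connected. So $X'$ satisfies (PB).
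\end{proof}

For $\beta\in G$ we write $X^\beta$ for the pullback of $X$ along $N\to G$, $n\mapsto\beta n$. In case (a), taking $\varphi=[d]$ shows that $X^\beta$ is a cover of $N$ satisfying (PB) for general $\beta$.

\section{Division points and Frobenius}

In this section and the next, $G$ is commutative and divisible, $\alpha\in G(K)$ generates a dense subgroup, and $\Gamma=\Z\alpha$. After a finite extension of $K$, the group $G$ is an extension of an abelian variety $A$ by the product of a split torus $T$ and a vector group. The vector group is trivial in characteristic $p$. We assume that this structure extends over $S$, and we let $\overline\alpha\in A(K)$ be the image of $\alpha$.

For an integer $n\geq1$ invertible in $K$, consider sequences $x=(x_i)_{i\geq0}$ in $G(K^{\rm sep})$ with $nx_{i+1}=x_i$, and set
\[
\Lambda_n=\{x_0=0\},\qquad V_n=\{x_0\in G[n^\infty]\},\qquad \A_n=\{x_0\in\alpha+G[n^\infty]\}.
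\]
Thus $\Lambda_n$ and $V_n$ are the products over $\ell\mid n$ of the integral and rational Tate modules. The set $\A_n$ is an affine space under $V_n$, on which $\Gal_K$ acts by affine transformations. Its class in $H^1(K,V_n)$ is the Kummer class of $\alpha$.

\begin{definition}
An element $\sigma\in\Gal_K$ is \emph{regular} if $\sigma-1$ is invertible on $V_n$. In that case $\sigma$ has a unique fixed point $b(\sigma)\in\A_n$, and we put
\[
\theta(\sigma)=\alpha-b(\sigma)_0\in G[n^\infty].
\]
\end{definition}

The regular elements form an open set on which $\theta$ is locally constant, and $\sigma$ fixes $\theta(\sigma)$.

\begin{lemma}\label{lem.primary}
Let $\sigma$ be a positive power of a Frobenius element at a closed point $v$ of $S[1/n]$. Then $\sigma$ is regular, and $\theta(\sigma)$ reduces to the $n$-primary component of $\alpha(v)$.
\end{lemma}

\begin{proof}
Regularity holds because a finite field has only finitely many rational torsion points. All terms of $b(\sigma)$ reduce into one finite group. The reduction of $b(\sigma)_0$ is thus infinitely $n$-divisible in that group, so its order is prime to $n$.
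\end{proof}

\begin{lemma}[Transfer]\label{lem.transfer}
Let $X\to U$ be a cover of $G$. Suppose that $\sigma$ is regular, that $\zeta$ is a multiple of $\theta(\sigma)$, and that $\beta\in\Gamma$ satisfies $\beta+\zeta\in U$. If $\sigma$ has no fixed point on the fiber over $\beta+\zeta$, then $X$ is obstructed.
\end{lemma}

\begin{proof}
Shrink $S$ so that $n$ is invertible and $\beta+\zeta$ extends to a point of $\cU$ over a finite \'etale cover of $S$. The hypotheses on $\sigma$ are open, so we may take $\sigma$ to be a Frobenius element at some $v$. By Lemma \ref{lem.primary}, $\beta+\zeta$ has the same reduction as some $\gamma\in\Gamma$. Then $\gamma\in U(K)$, and Frobenius at $v$ has no fixed point on the fiber over $\gamma$.
\end{proof}

We will use the following known results, for $K$ finitely generated.
\begin{itemize}
\item[(K1)] The group $A(K)$ is finitely generated, and $K^\times$ is free modulo torsion. In particular, the Kummer map $A(K)\otimes\Q_\ell\to H^1(K,V_\ell A)$ is injective.
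\item[(K2)] The Galois module $V_\ell A$ is semisimple, with commutant $\End(A)\otimes\Q_\ell$. For almost all $\ell$, the module $A[\ell]$ is semisimple, with commutant $\End(A)/\ell$. This is due to Faltings, Zarhin and Mori; see \cite{FW,SZ,Zar}.
\item[(K3)] If $\ell$ is large in terms of $r$ and $H\subseteq\GL_r(\F_\ell)$ acts semisimply, then $H^1(H,\F_\ell^r)=0$ \cite[Theorem E]{Nori}.
\end{itemize}
Note also that $\End(A)\to A(K)$, $\phi\mapsto\phi(\overline\alpha)$, is injective, because $\overline\alpha$ generates a dense subgroup.

Over number fields the next statement is due to Ribet and Bertrand \cite{Rib,Ber}. We give a proof which covers all finitely generated fields.

\begin{proposition}\label{prop.kummer}
Assume that $T=0$. There is a finite set of primes $\Sigma_0$ such that, for $n$ prime to $\Sigma_0$, every translation of $\A_n$ by an element of $\Lambda_n$ is induced by an element of $\Gal_K$.
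\end{proposition}

\begin{proof}
Vector groups are uniquely divisible in characteristic zero, so we may assume $G=A$, of dimension $g$. Let $\Delta_m$ be the absolute Galois group of $K(A[m])$, and let $c\colon\Delta_\ell\to A[\ell]$ be the Kummer homomorphism of $\alpha$. By Nakayama's lemma, it suffices to show that $c$ maps $\bigcap_i\Delta_{n^i}$ onto $A[\ell]$ for each $\ell\mid n$. We may take $\ell$ large, independently of $n$.

First, $c$ is surjective. By (K2) its image is the kernel of some $\phi\in\End(A)/\ell$. By (K3) we have $\phi(\alpha)=0$ in $A(K)/\ell$. For large $\ell$ the map $\End(A)/\ell\to A(K)/\ell$ is injective, so $\phi=0$.

If the assertion fails, then there are a simple quotient $W$ of $A[\ell]$, a multiple $m$ of $\ell$, and a prime $\ell'\mid n$, such that $W$ is an equivariant quotient of $\Delta_m/\Delta_{m\ell'}$. Fix a Frobenius element $\sigma_0$ at a closed point of $S$, with eigenvalues $\lambda_1,\dots,\lambda_{2g}$ on $A$. These all have the same absolute value, which exceeds $1$. Hence for large $\ell$,
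\[
\ell\nmid\prod_{i,j,k}(\lambda_i\lambda_j-\lambda_k)\cdot\prod_i\big(\lambda_i^{(2g)!}-1\big).
\]
If $\ell'\mid m$, then $\Delta_m/\Delta_{m\ell'}$ embeds in $\End(A[\ell'])$. This forces $\ell'=\ell$, and comparing eigenvalues of $\sigma_0$ shows that $\ell$ divides the first product.

If $\ell'\nmid m$, then $\Delta_m/\Delta_{m\ell'}$ is a normal subgroup $M$ of the Galois image in $\GL_{2g}(\F_{\ell'})$. A Sylow $\ell$-subgroup $P$ of $M$ surjects onto $W$. Since $\ell>2g$ and $\ell\ne\ell'$, the group $P$ is diagonalizable over $\overline\F_{\ell'}$. Its normalizer permutes its characters, and so acts on $P$ through a subgroup of $S_{2g}$. By the Frattini argument, the Galois image is generated by this normalizer and by $M$, which acts trivially on $W$. So $\sigma_0^{(2g)!}$ is trivial on $W$, and $\ell$ divides the second product. Both cases are contradictory.
\end{proof}

\section{Torsion in the toric part}

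We now take $n=\ell$ to be prime. Theorem C follows from the next proposition, together with Lemma \ref{lem.primary} and Chebotarev's theorem.

\begin{proposition}\label{prop.toric}
Assume that $T\neq0$. Then $T[\ell^\infty]$ has a subgroup $\mathcal C\cong\Q_\ell/\Z_\ell$, each element of which is a multiple of $\theta(\sigma)$ for some regular $\sigma$.
\end{proposition}

\begin{proof}
It suffices to find $\sigma$ for which the order of $\theta(\sigma)$, divided by the order of its image in $A$, is arbitrarily large. Indeed, the set of multiples of the $\theta(\sigma)$ that lie in $T$ is then infinite and stable under multiplication by integers. By K\"onig's lemma it contains a copy of $\Q_\ell/\Z_\ell$.

Fix a Frobenius element $\sigma_0$ at a closed point of $S[1/\ell]$ with residue field $\F_q$. We say that an eigenvalue has weight $i$ if its complex absolute values equal $q^{i/2}$. Then $V_\ell=V^1\oplus V^2$ according to the weights of $\sigma_0$. Here $V^2=V_\ell T$ is Galois stable and $V^1\cong V_\ell A$. We identify $\A_\ell$ with $V_\ell$ by taking $b(\sigma_0)$ as the origin.

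Let $\mathcal G$ be the image of $\Gal_K$ in the affine group of $\A_\ell$. It is a compact $\ell$-adic Lie group, with Lie algebra $\fg$. Let $\mathcal N\subseteq\mathcal G$ be the subgroup acting trivially on $V^2$ and on $V_\ell/V^2$, and let $\fu$ be its Lie algebra. The elements of $\fu$ are affine vector fields
\[
x\longmapsto\lambda(x^1)+a+c,\qquad\lambda\in\Hom(V^1,V^2),\quad a\in V^1,\quad c\in V^2.
\]
Under conjugation by $\sigma_0$, the terms $\lambda$ and $a$ have weight $1$, the term $c$ has weight $2$, and $\fg/\fu$ has weight $0$. Therefore
\[
\fg=\fg^0\oplus\fu^1\oplus\fu^2,
\]
where $\fu^1$ consists of pairs $(\lambda,a)$ and $\fu^2$ of translations $c$. The elements of $\fg^0$ vanish at the origin, since $V_\ell$ has no part of weight $0$.

\begin{claim}\label{claim.orbit}
For every $u\in\exp(\fu)$ there is a regular $\sigma$ with $b(\sigma)=u\cdot0$.
\end{claim}

\begin{proof}[Proof of claim]
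Choose positive integers $m_j$ with $\sigma_0^{m_j}\to1$. The commutators $u\sigma_0^{m_j}u^{-1}\sigma_0^{-m_j}$ lie in $\exp(\fu)$ and tend to $1$. As $\mathcal N$ is open in $\exp(\fu)$, we get $u\sigma_0^{m_j}u^{-1}\in\mathcal G$ for large $j$. This element is regular and fixes $u\cdot0$.
\end{proof}

The orbit of the origin under $\exp(s\xi)$ is $sc$ when $\xi=c\in\fu^2$. It is $sa+\frac12s^2\lambda(a)$ when $\xi=(\lambda,a)\in\fu^1$. If some $c$ or some $\lambda(a)$ is nonzero, then we are done by taking $s=\ell^{-i}$ with $i\to\infty$ in Claim \ref{claim.orbit}.

Suppose then that $\fu^2=0$ and that $\lambda(a)=0$ on $\fu^1$. For two elements of $\fu^1$, polarization gives $\lambda(a')+\lambda'(a)=0$. Their bracket lies in $\fu^2$, so $\lambda(a')-\lambda'(a)=0$. Thus $\lambda(a')=0$.

Let $W\subseteq V_\ell A$ be the space of all the vectors $a$. It is Galois stable because $\mathcal N$ is normal. The algebra $\fg$ fixes the origin of the quotient of $\A_\ell/V^2$ by $W$, hence so does an open subgroup of $\mathcal G$. The Kummer class of $\overline\alpha$ therefore vanishes in $H^1(K,V_\ell A/W)$. By (K2), $W$ is the kernel of some $\phi\in\End(A)\otimes\Q_\ell$. By (K1) we have $\phi(\overline\alpha)=0$, and so $\phi=0$ and $W=V_\ell A$.

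It follows that every $\lambda$ vanishes, and that $\fu$ is the space of translations by $V^1$. In particular, $V^1$ is Galois stable, so the sequence
\[
0\to V_\ell T\to V_\ell\to V_\ell A\to0
\]
splits. Up to sign, its class is the Kummer class of the point of $A^\vee(K)^{\dim T}$ which classifies the semiabelian quotient of $G$. By (K1) this point is torsion. Hence there is a homomorphism $\chi\colon G\to\Gm$ which is nontrivial on $T$, and for reasons of weight it kills $V^1$. An open subgroup of $\mathcal G$ fixes the origin of $\A_\ell/V^1$. So $\chi(\alpha)$ is, up to a root of unity, infinitely $\ell$-divisible in a finite extension of $K$. By (K1) it is a root of unity, contradicting the density of $\Z\alpha$.
\end{proof}

The Zariski closure $N$ of $\mathcal C$ is a nontrivial subtorus of $T$. We next produce integral fibers over translates of points of $\mathcal C$. In characteristic zero we use a theorem of Zannier \cite[Theorem 2.1]{Zan10}, which builds on \cite{DZ}:
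\begin{itemize}
\item[(Z)] If a cover of $\Gm^r$ over a number field $k$ satisfies (PB), then its fibers over all torsion points outside a proper closed subset are integral over the maximal cyclotomic extension of $k$.
\end{itemize}

\begin{proposition}\label{prop.torsionfiber}
Let $X$ be a minimal cover of $G$ for which $N$ is in case \textup{(a)} of Lemma \ref{lem.dichotomy}. Then there are $\beta\in\Gamma$ and $\zeta\in\mathcal C$ such that $\beta+\zeta\in U$ and the fiber over $\beta+\zeta$ is integral over $K(\zeta)$.
\end{proposition}

\begin{proof}
In characteristic zero, choose $\beta\in\Gamma$ such that $X^\beta$ satisfies (PB). By Lemma \ref{lem.stable}, (PB) persists at a general closed point $s$ of $S_\Q$. Apply (Z) over the number field $\kappa(s)$, and use that $\mathcal C$ is dense in $N$. This gives $\zeta\in\mathcal C$ with an integral fiber over $\kappa(s)(\zeta)$. A finite \'etale cover of a normal local scheme with integral closed fiber has integral generic fiber, so this $\zeta$ works.

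In characteristic $p$, let $F=\overline\F_p$ and let $S'$ be a component of $S\otimes F$. We regard $N$ as a torus over $F$, and each $X^\beta$ as a cover of an open subset of $S'\times N$. Choose $\beta_0\in\Gamma$ and $s\in S'(F)$ with $\beta_0(s)\in\cU$. Let $V\to N$ be a connected component of the restriction of $X^{\beta_0}$ to $\{s\}\times N$. The $\beta\in\Gamma$ with $\beta(s)=\beta_0(s)$ are dense in $G$. So by (a) we can choose such a $\beta$ for which $X^\beta\times_NV$ is connected over $\overline K$.

We claim that $F(N)$ is separably closed in the function field of $X^\beta$. If not, $X^\beta$ dominates $S'\times Y$ for a cover $Y$ of $N$ over $F$ of degree at least $2$. By normality this map extends over the generic point of $\{s\}\times N$. Since $\beta(s)=\beta_0(s)$, it follows that $V$ dominates $Y$. Then $Y\times_NV$ is disconnected, and hence so is $X^\beta\times_NV$, a contradiction.

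Thus $X^\beta\to N$ has geometrically irreducible generic fiber. Its fiber over a general point of $N(F)$ is irreducible, and we may take that point to be some $\zeta\in\mathcal C$. The fiber of $X$ over $\beta+\zeta$ is then integral even over $KF$.
\end{proof}

\section{Vector extensions modulo $p$}

In this section $K$ has characteristic zero. Let $E$ be an extension of an abelian variety $A$ of dimension $g\ge1$ by a vector group of dimension $r\geq0$. We assume that $E$ is \emph{anti-affine}, meaning that $\cO(E)=K$. Let $w$ be a closed point of $S$ with residue characteristic $p$. Multiplication by $p$ on $E_w$ kills the vector group, so
\[
A'_w:=pE_w
\]
is an abelian subvariety of $E_w$, and it maps onto $A_w$ by an isogeny.

Recall that in characteristic zero every connected finite \'etale cover of an algebraic group is an isogeny; see \cite{BS}.

\begin{theorem}\label{thm.vector}
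Let $X\to U$ be a cover of $E$ of degree at least $2$ which satisfies \textup{(PB)}. For all closed points $w$ in a dense open subset of $S$, the variety $A'_w$ meets $\cU$. Moreover, no surjective homomorphism from an abelian variety onto $A'_w$, defined over $\overline{\kappa(w)}$, lifts to $X$ over $\cU$.
\end{theorem}

\begin{proof}
We use induction on $\dim E$. We may extend $K$ and replace $X$ by a minimal intermediate cover. Then $X$ is ramified, and by purity its branch locus $B$ is a divisor.

Let $N$ be the identity component of the stabilizer of $B$, and suppose first that $N\neq0$. The cover $\overline X$ is \'etale over a general coset of $N$, so its components there are isogenies. Thus $N$ is in case (b) of Lemma \ref{lem.dichotomy}, and $[d]^*X$ comes from a cover $X'$ of $E/N$ satisfying (PB). If a homomorphism $h$ onto $A'_w$ lifts to $X$, then so does $h\circ[d]=[d]\circ h$. Hence $h$ lifts to $[d]^*X$, and its composite with $E_w\to(E/N)_w$ lifts to $X'$. Induction then gives the assertion about lifts, once we know that $A'_w$ meets any given dense open subset of $E$ for general $w$. That is Claim \ref{claim.dense} below, whose proof does not involve $X$. We may therefore assume that $B$ has finite stabilizer.

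Suppose that the theorem fails on a dense set of points $w$. Choose an ultrafilter on this set containing its intersection with each dense open subset of $S$, and use ``almost all'' in that sense. The ultraproduct $k$ of the fields $\overline{\kappa(w)}$ is algebraically closed and contains $K$. Any finite collection of data of finite type over $k$ is defined over a finitely generated subring, and so specializes to $\overline{\kappa(w)}$ for almost all $w$.

\begin{claim}\label{claim.dense}
If $Y\subsetneq E_k$ is closed, then $A'_w\not\subseteq Y_w$ for almost all $w$.
\end{claim}

\begin{proof}[Proof of claim]
The ultraproduct of the groups $A'_w(\overline{\kappa(w)})$ is a subgroup of $E(k)$ which maps onto $A(k)$. The quotient of $E_k$ by its closure is a quotient of a vector group, hence is affine, hence is trivial.
\end{proof}

So for almost all $w$, some homomorphism onto $A'_w$ lifts. Dividing its source by the identity component of its kernel does not affect the existence of a lift to an \'etale cover. We thus obtain an \'etale isogeny $A''_w\to A'_w$ and a rational lift $f_w\colon A''_w\dashrightarrow X_w$. Choose nonzero vectors $D_w\in\Lie A''_w\subseteq\Lie E_w$. Together they define a nonzero invariant vector field $D$ on $E_k$.

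\emph{Step 1: a divisor which is nonpositive on the lifts.}
Let $\overline E\to A$ be the projective bundle completing the affine bundle $E\to A$. Let $\rho\colon\widetilde X\to\overline E$ be a smooth projective completion of $X$, and put $W=\rho^{-1}(E)$. The field $D$ lifts to a rational vector field $\widetilde D$ on $W_k$. Let $R$ be its polar divisor. Then $\widetilde D$ is a section $s$ of $T_W(R)$ whose zero scheme $Y$ has codimension at least $2$. Both $R$ and $Y$ are disjoint from $X$.

The divisor $R$ has a component which is not contracted by $\rho$. Otherwise $\widetilde D$ would be regular along a ramified divisor over each component of $B$. A local equation $u$ of that component has the form $v^e\cdot(\text{unit})$ upstairs, with $e\geq2$, and so $Du$ would vanish along it. Thus $D$ would be tangent to $B$, which is impossible as $B$ has finite stabilizer.

Let $X'\to\widetilde X_k$ be the blowup of the closure of $Y$, with exceptional divisor $F$. Let $\Delta$ be the pullback of the closure of $R$, minus $F$. For almost all $w$ we regard $f_w$ as a map to $X'_w$; it is defined in codimension one. On $A''_w$ the vector field $D_w$ is regular, and $df_w(D_w)=f_w^*\widetilde D$. So $f_w^*s$ is divisible by a local equation of $f_w^*R$. In other words,
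\begin{equation}\label{eq.nonpositive}
f_w^*\Delta\leq0.
\end{equation}

\emph{Step 2: the same divisor is positive on average.}
Let $L$ be very ample on $A$, and let $\xi$ be the class of $\overline E\smallsetminus E$. We use the same letters for their pullbacks. The sheaf $\mathcal E$ of affine linear functions on $E\to A$ is an extension of trivial bundles. Hence $\xi$ is nef and $\xi^{r+1}=0$. Also, $f_w^*\xi$ is trivial.

The closure of a prime divisor of $E$ has class $j\xi+M$ with $M$ a line bundle on $A$. It gives a nonzero section of $\operatorname{Sym}^j\mathcal E\otimes M$, so $M$ has a nonzero section. Moreover, $M$ is nontrivial, since $E$ has no nonconstant regular functions. The intersection of this closure with $\xi^rL^{g-1}$ is therefore $M\cdot L^{g-1}>0$. Since $F$ pushes forward to zero, we conclude that
\[
\Delta\cdot\xi^r\cdot L^{g-1}>0.
\]

Let $P=|L|^{g-1}$ parametrize complete intersection curves in $A_k$, and let $\mathcal X\subseteq X'\times P$ be the family of their preimages. Over $X'$ it is a product of projective bundles, so its generic fiber over $P$ is an integral projective variety of dimension $r+1$. Write $\Delta=H_1-H_2$ with $H_1$ and $H_2$ ample. On this generic fiber,
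\[
(j\xi+H_1)^{r+1}-(r+1)(j\xi+H_1)^r\cdot H_2=(r+1)\,j^r\,\Delta\cdot\xi^r+O(j^{r-1}),
\]
which is positive for $j\gg0$. Siu's inequality \cite[Theorem 2.2.15]{Laz} says that a difference $H-H'$ of nef classes in dimension $n$ is big if $H^n>nH^{n-1}\cdot H'$. So $j\xi+\Delta$ is big on the generic fiber. Thus there are $m\geq1$ and an effective divisor $\Theta$ on $\mathcal X$ such that
\[
\Theta\sim m(j\xi+\Delta)-L
\]
over a dense open subset of $P$.

\emph{Step 3: conclusion.}
The points of $X'$ whose whole fiber in $\mathcal X$ lies in $\Theta$ form a proper closed subset. By Claim \ref{claim.dense}, for almost all $w$ the image of $f_w$ is not contained in it. Fix such a $w$, take a general curve in $A_w$ from our family, and let $C\subseteq A''_w$ be a component of its preimage. Since $A''_w\to A_w$ is finite, $C$ lies in the domain of $f_w$. It is not mapped into $\Theta$, nor into the support of $\Delta$. By \eqref{eq.nonpositive},
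\[
0\leq\deg_Cf_w^*\Theta=m\deg_Cf_w^*\Delta-L\cdot C<0,
\]
which is absurd.
\end{proof}

\begin{corollary}\label{cor.vector}
Let $Z$ be a Galois cover of $E$ satisfying \textup{(PB)}. For all $w$ in a dense open subset of $S$ and all $m\geq1$, the pullback of $Z$ along $[m]\colon A'_w\to E_w$ is nonempty and geometrically connected. If $E=A$, the same holds for $K$ of any characteristic, with $A'_w=A_w$.
\end{corollary}

\begin{proof}
Let $H$ be the Galois group. Apply Theorem \ref{thm.vector} to the covers $Z/D$, for all subgroups $D\subsetneq H$. It shows that the geometric monodromy group of the pullback is contained in no such $D$. If $E=A$, the geometric connectedness of $[\,|H|\,]^*Z$ spreads out over an open subset of $S$, and Lemma \ref{lem.stable} applies in each fiber.
\end{proof}

\section{Proof of the main theorems}

By Proposition \ref{prop.reduce}, Theorems A and B follow from the next statement.

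\begin{theorem}\label{thm.main}
Every minimal cover $X$ of $G$ is obstructed.
\end{theorem}

\begin{proof}
We use induction on $\dim G$, so that Theorem A is available in smaller dimension. We extend $K$ freely.

\emph{Reduction to a dense cyclic subgroup.}
For $\gamma\in\Gamma$, let $N_\gamma$ be the identity component of the closure of $\langle\gamma\rangle$. It has a dense cyclic subgroup contained in $\Gamma$. Hence it is commutative and divisible.

The groups $N_\gamma$ generate a connected closed subgroup $G_1$, which is normalized by $\Gamma$ and hence normal. The image of $\Gamma$ in $G/G_1$ is a finitely generated torsion group. An algebraic group modulo its center is linear, so this image is finite by the Burnside--Schur theorem. It is also dense, and therefore $G_1=G$.

Suppose that every $N_\gamma$ were in case (b) of Lemma \ref{lem.dichotomy}. Composing finitely many of the resulting actions, we could apply Lemma \ref{lem.homogeneous} and conclude that $X$ is an isogeny. So some $N=N_\gamma$ is in case (a). Choose $\beta\in\Gamma$ such that the cover $X^\beta$ of $N$ satisfies (PB). If $N\neq G$, then Theorem A for $N$ gives an integral fiber of $X$ over a point of $\Gamma$, and we are done.

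We may thus assume that $G$ is commutative and divisible and that $\Gamma=\Z\alpha$. If any subgroup $N\neq0$ is in case (b), then Theorem A for $G/N$ gives an integral fiber of $[d]^*X$, and hence of $X$. So we may also assume that every nontrivial subgroup is in case (a).

\emph{Case 1: $T\neq0$.}
Choose a prime $\ell>\deg X$ invertible in $K$, and extend $K$ so that $G[\ell]$ is rational. The field $K(\A_\ell)$ cut out by the action on $\A_\ell$ is then a pro-$\ell$ extension of $K$. Take $\mathcal C$ as in Proposition \ref{prop.toric}, and $\beta,\zeta$ as in Proposition \ref{prop.torsionfiber}. Let $\sigma$ be a regular element such that $\zeta$ is a multiple of $\theta(\sigma)$.

The image of $\Gal_{K(\zeta)}$ in the permutation group of the fiber over $\beta+\zeta$ is transitive, and has order prime to $\ell$. So the subgroup $\Gal_{K(\A_\ell)}$ has the same image. Multiplying $\sigma$ by an element of this subgroup, we can arrange that $\sigma$ has no fixed point on the fiber, without changing $\theta(\sigma)$. Now apply Lemma \ref{lem.transfer}.

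\emph{Case 2: $T=0$ and $A\neq0$.}
Let $E$ be the smallest subgroup of $G$ with affine quotient. It is anti-affine \cite{Bri}, it maps onto $A$, and it has the same torsion points as $G$. In characteristic $p$ we simply have $E=G=A$. Choose $\beta\in\Gamma$ such that the cover $X^\beta$ of $E$ satisfies (PB). Extend $K$ so that the Galois closure $Z$ of $[d]^*X^\beta$ is geometrically connected. By Lemma \ref{lem.stable}, $Z$ satisfies (PB). Let $h$ be an element of its Galois group with no fixed point on the fiber of $[d]^*X^\beta$.

Choose $w$ as in Corollary \ref{cor.vector}. Write $\F_q$ for its residue field and $p$ for its characteristic, and set $m=|G_w(\F_q)|$. Let $\Sigma$ consist of the set $\Sigma_0$ of Proposition \ref{prop.kummer} and of the primes dividing $pdm$. Let $f$ be a large prime. For $\ell\in\Sigma$, Frobenius and its $f$-th power generate the same closed group of automorphisms of $A'_w(\overline\F_q)[\ell^\infty]$. So the $\Sigma$-primary part of $A'_w(\F_{q^f})$ lies in $A'_w(\F_q)$, and is killed by $m$.

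The pullback of $Z$ along $[m]\colon A'_w\to E_w$ is geometrically connected. By the Lang--Weil form of Chebotarev's theorem, for large $f$ there is a point $y\in A'_w(\F_{q^f})$ whose Frobenius class in this cover is that of $h$. The fiber of $X$ over $\beta(w)+dmy$ then has no $\F_{q^f}$-point. The order $n$ of $dmy$ is prime to $\Sigma$. Lift $dmy$ to a point $\zeta\in G[n]$, and let $\sigma_0$ be the $f$-th power of a corresponding Frobenius element at $w$. Then $\sigma_0$ fixes $\zeta$, and has no fixed point on the fiber over $\beta+\zeta$. By Lemma \ref{lem.primary}, $\sigma_0$ is regular for $\A_n$. Moreover $\theta(\sigma_0)=0$, because $\alpha(w)$ is killed by $m$.

Choose $u\in V_n$ with $u_0=-\zeta$. Since $\sigma_0$ fixes $\zeta$, the vector $t=(1-\sigma_0)u$ lies in $\Lambda_n$. By Proposition \ref{prop.kummer}, some $\tau\in\Gal_K$ acts on $\A_n$ as translation by $t/d\in\Lambda_n$. Then $\tau^d$ translates by $t$, and acts trivially on the fiber over $\beta+\zeta$. The element $\sigma=\tau^d\sigma_0$ is regular, with $b(\sigma)=b(\sigma_0)+u$. Thus $\theta(\sigma)=\zeta$, and Lemma \ref{lem.transfer} applies.

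\emph{Case 3: $T=0$ and $A=0$.}
Here $G=\Ga$ and $K$ has characteristic zero. Specialize at a closed point of $S_\Q$ where $\alpha$ is nonzero and $X$ remains geometrically connected. Hilbert's theorem over the residue field gives an integral fiber over an integer multiple of $\alpha$. The corresponding fiber over $K$ is integral as well.
\end{proof}

\section{An application to linear recurrences}

We finish with the analog in positive characteristic of Zannier's theorem \cite{Zan00}. The deduction is the same as in characteristic zero.

\begin{corollary}[Pisot's $d$-th root conjecture in characteristic $p$]
Let $K$ be a finitely generated field of characteristic $p>0$, let $d\geq1$, and let $a(n)$ be a linear recurrence sequence in $K$. If $a(n)$ is a $d$-th power in $K$ for all large $n$, then $a(n)=b(n)^d$ for a linear recurrence sequence $b(n)$ in $\overline K$.
\end{corollary}

\begin{proof}
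The class of linear recurrence sequences in $\overline K$ is stable under taking $p$-th roots, under interlacing, and under changing finitely many terms. So we may assume that $d$ is prime to $p$, and we may work on each residue class modulo a fixed integer $M$. Take $M$ divisible by a large power of $p$, and by the order of the torsion in the group generated by the characteristic roots. After extending $K$, on each residue class the sequence has the form $f(\alpha^n)$ for large $n$. Here $f$ is a Laurent polynomial, which we may assume nonzero, and $\alpha\in\Gm^r(K)$ generates a dense subgroup.

Extend $K$ again so that the components of $y^d=f(x)$ are geometrically connected. By hypothesis, no arithmetic progression of exponents $n$ avoids the rational points of all these components. By Theorem B, one of them is an isogeny. So $f(x^m)=h(x)^d$ for some $m\geq1$ and some Laurent polynomial $h$ over $\overline K$. Choose $\beta$ with $\beta^m=\alpha$, and set $b(n)=h(\beta^n)$.
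\end{proof}

Our argument produces a coset of finite index, but it says little about the remaining elements of $\Gamma$. This suggests the following.

\begin{question}
Let $\Gamma=\Z\alpha$ be dense in $G$, and let $X$ satisfy \textup{(PB)}. Does the set of integers $n$ for which the fiber over $n\alpha$ is not integral always have density zero?
\end{question}

\end{document}
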